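# Stable solutions of semilinear equations with analytic nonlinearity in dimension three are one-dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded stable solutions of $\Delta u=f(u)$ in $\mathbb R^3$ are one-dimensional for every real-analytic $f$, and more generally for every $f\in C^1$ satisfying a mild condition at its zeros. This settles Dancer's conjecture in dimension three for these nonlinearities, and gives a symmetry theorem in four-dimensional half-spaces.

## 1. Introduction

We consider bounded classical solutions of
$$\Delta u=f(u),\qquad f=W'\in C^1(\mathbb R).\tag{1.1}$$
They are critical points of $\int\frac12|\nabla u|^2+W(u)$. A solution is *stable* if
$$Q(\xi):=\int|\nabla\xi|^2+f'(u)\xi^2\ge0$$
for all compactly supported Lipschitz $\xi$. It is *one-dimensional* if it depends only on $e\cdot x$ for some unit vector $e$.

### 1.1. Dancer's conjecture

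Dancer [6] proposed that in low dimensions stability forces one-dimensional symmetry, whatever the nonlinearity. This holds in the plane [1, 9] and fails in dimension eight [15].

**Conjecture** (Dancer, dimension three). *Every bounded stable solution of (1.1) in $\mathbb R^3$ is one-dimensional.*

For the Allen–Cahn nonlinearity $f(u)=u^3-u$, this was proved by Chan, Fernández-Real, Figalli, Florit-Simon and Serra [4], and independently by Liu, Luo, Wang, Wei, Wei and Wu [11]. The preprint [14] reaches dimension seven. All three works concern the quartic potential only.

### 1.2. What changes for a general potential

The proofs in [4, 11] rest on the estimates of Wang and Wei [19] for layers between two nondegenerate wells. A general $f$ presents three further difficulties. Layers may have slowly decaying tails. The wells seen at infinity need not be global minima of $W$, so Modica's inequality [13] is not available relative to them. Finally, with several wells, neighboring layers can have the same orientation, and then they repel each other.

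### 1.3. Main results

**Definition.** A zero $b$ of $f$ is *tame* if, in a punctured neighborhood of $b$,
$$f\ne0\qquad\text{and}\qquad |f'|\,|W-W(b)|\le Cf^2 .$$
If $f'(b)=0$ and $W$ has a local maximum at $b$, we also require $\liminf_{t\to b}(t-b)f'(t)/f(t)>1$.

Simple zeros are tame. So are all zeros of finite order of a smooth function, and the zeros of $\pm|t|^p$ and $\pm|t|^{p-1}t$ for $p>1$, and of $e^{-1/t^2}$.

**Theorem 1.1.** *Let $f\in C^1(\mathbb R)$ have only tame zeros. Then every bounded stable solution of (1.1) in $\mathbb R^3$ is one-dimensional. In particular, Dancer's conjecture holds in $\mathbb R^3$ for every real-analytic $f$.*

The case $f\equiv0$ is Liouville's theorem. No assumption is made on the number, depth or nondegeneracy of the wells, or on the growth of the energy. For example, the theorem covers all polynomials, $\sin u$, and the potentials $|1-u^2|^p$ with $p\geq2$. It does not settle the conjecture for arbitrary $f\in C^1$, whose zeros may accumulate, and it says nothing about higher dimensions.

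**Corollary 1.2.** *Let $f$ be as in Theorem 1.1, with $f(0)\le0$. Every bounded positive solution of (1.1) in $\{x_4>0\}\subset\mathbb R^4$ that vanishes on the boundary depends only on $x_4$.*

*Proof.* We use two results of Berestycki, Caffarelli and Nirenberg [2, 3]. If $f(0)\le0$, then $\partial_4u>0$. If $f(\sup u)\ge0$, then $u=u(x_4)$. By the first, $u$ is stable, and hence so is its limit $\bar u:\mathbb R^3\to\mathbb R$ as $x_4\to\infty$. By Theorem 1.1, $\bar u$ is constant or a monotone one-dimensional profile. Thus $\sup u=\sup\bar u$ is a zero of $f$, and the second result applies. ∎

### 1.4. Related works

When $f$ has constant sign, Dupaigne and Farina [7] proved rigidity up to dimension ten. Liu, Wang, Wei and Wu [12] treated sign-changing $f$ that admit no nonconstant stable one-dimensional solution, under a nondegeneracy condition. Hu [10] studied limits of translates for general double-well potentials in $\mathbb R^3$.

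The overall strategy here comes from [5, 4]. One isolates a cluster of curved points, transfers stability to a level set, applies Pogorelov's area argument [16], and ends with a logarithmic cutoff. Separating layers by the positive part of a derivative is an idea of [4]. The function $\max\{|\nabla u|,\lambda\sqrt{2|W|}\}$ of Lemma 3.2 combines the test functions of [18] and [11]. The new ingredients are a flatness theorem that replaces the Wang–Wei theory, and a gluing of test functions at a single scale that needs no rate of convergence.

### 1.5. Organization of the paper

Section 2 collects preliminaries. Section 3 defines the bad set and strengthens the stability inequality. Section 4 proves the flatness theorem, and Section 5 derives a geometric form of stability. Theorem 1.1 is proved in Section 6. The appendix contains two lemmas on surfaces.

## 2. Preliminaries

### 2.1. Notation

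From now on $u$ is a bounded stable solution in $\mathbb R^3$ that is **not** one-dimensional, and we seek a contradiction. Constants may depend on $f$ and $u$. By elliptic estimates, $u$ is bounded in $C^{2,1/2}(\mathbb R^3)$. Set
$$g=|\nabla u|,\quad \nu=\nabla u/g,\quad \mathcal A=|D\nu|,\quad \kappa=g^2\mathcal A^2=|D^2u|^2-|\nabla g|^2,$$
with $\kappa=0$ where $g=0$. We write $\kappa(E)=\int_E\kappa$. On regular level sets, $|\mathrm{II}|\le\mathcal A$.

The pressure $P=W(u)-g^2/2$ and the stress tensor $T=(g^2/2+W(u))\,\mathrm{Id}-\nabla u\otimes\nabla u$ satisfy
$$\operatorname{div}T=0,\qquad T\nabla u=P\nabla u,\qquad |\nabla P|=g^2|\nu\operatorname{div}\nu-D_\nu\nu|\le2g^2\mathcal A.\tag{2.1}$$
The Sternberg–Zumbrun identity [18] is
$$Q(g\zeta)=\int g^2|\nabla\zeta|^2-\kappa\zeta^2.\tag{2.2}$$
It gives $\kappa(B_R(x))\le CR$ for all $x$ and $R$.

We write $x=(x',x_3)$. Discs in $\mathbb R^2$ are denoted by $D_\rho$, and intrinsic balls on a surface by $D(y,\rho)$.

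### 2.2. Two facts about surfaces

Both lemmas concern embedded $C^2$ surfaces in $\mathbb R^3$ and are proved in the appendix.

**Lemma 2.1** (Area and curvature). *Let $d$ be the intrinsic distance to a closed subset of the surface, and suppose that $\{0<d\le r\}$ is relatively compact. For $0<\ell\le r$ and $p\in\{2,4\}$,*
$$\frac{p(p-1)}{r^2}\int_{0<d<r}\Big(1-\frac dr\Big)^{p-2}\le\frac12\int_{0<d<r}|\mathrm{II}|^2\Big(1-\frac dr\Big)^p+\frac{16}{\ell^2}\operatorname{Area}\{0<d<\ell\}.$$

**Lemma 2.2** (Discs). *For every $\varepsilon>0$ there is $\delta_1>0$ with the following property. Suppose that $D(y,100r)$ is relatively compact and $\int_{D(y,100r)}|\mathrm{II}|^2\le\delta_1$. Then:*

1. *On $D(y,10r)$ the intrinsic distance is at most twice the Euclidean distance, and intrinsic balls of radius $\rho\le r$ have area comparable to $\rho^2$.*
2. *The surface $D(y,10r)\cap B_r(y)$ lies within $\varepsilon r$ of a plane $\Pi$. It separates, in $B_r(y)$, the two components of $\{\operatorname{dist}(\cdot,\Pi)>\varepsilon r\}$.*

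We also use a standard consequence of the Michael–Simon inequality: a relatively compact ball $D(y,\rho)$ has either area at least $c\rho^2$ or $\int|\mathrm{II}|^2\ge c$.

### 2.3. One-dimensional limits

Let $\mathcal O$ be the closure in $C^2_{\rm loc}$ of the translates of $u$. Its elements are stable. If $\kappa$ vanishes on a ball for one of them, then two independent directional derivatives vanish on a smaller ball. By unique continuation, that element is one-dimensional.

It is classical that a one-dimensional element is of one of two kinds. Either it is a constant $b$ with $f(b)=0\le f'(b)$, or it is a *layer*. A layer is a strictly monotone profile joining two zeros of $f$ at which $W$ takes the same value, and $W$ is larger in between. In both cases $P$ is constant.

Set $Z_\delta=\{x:\kappa(B_1(x))\ge\delta\}$. By (2.2),
$$\big|\{\operatorname{dist}(\cdot,Z_\delta)\le L\}\cap B_R(x)\big|\le C(\delta,L)\,R\qquad\text{for }R\ge1.\tag{2.3}$$
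Compactness and Fatou's lemma give the following.

> **(C)** Given $L$ and $\varepsilon$, there is $\delta>0$ such that, for every $x\notin Z_\delta$, the function $u$ is $\varepsilon$-close in $C^2(B_L(x))$ to a one-dimensional element of $\mathcal O$.

In particular, such elements exist.

**Lemma 2.3.** *$P$ has the same value on all one-dimensional elements of $\mathcal O$.*

*Proof.* Tame zeros are isolated, so only finitely many values occur. Suppose that there are at least two. Take a smooth $\Phi$ that is identically $0$ near one of them and identically $1$ near all the others.

By (C), outside some $Z_\delta$ the function $\Phi(P)$ is locally constant and equal to $0$ or $1$. By (2.3) and the Poincaré inequality, its mean over any ball of radius $R$ is within $C/R$ of $\{0,1\}$. This mean depends continuously on the center, and it takes both values $0$ and $1$. For large $R$ this is impossible. ∎

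Normalize $W$ so that this value is $0$. We call the constants $b_0<\dots<b_n$ in $\mathcal O$ the *wells*. Then $W(b_j)=0$, and every layer joins two consecutive wells. Let $\omega(t)$ be the distance from $t$ to the set of wells, and put $G=\sqrt{2|W|}$. On a layer, $g=G(u)$. Fix $t_j\in(b_{j-1},b_j)$ and set
$$\Sigma_j=\{u=t_j\},\qquad\Sigma=\bigcup_{j=1}^n\Sigma_j .$$
We allow $n=0$.

Near a well $b$ we have
$$|f'|G^2\le Cf^2,\qquad G^2\le C|t-b||f|,\qquad|f|\le CG.\tag{2.4}$$
The first bound is tameness. It makes $(W/f)'$ bounded, and $W/f\to0$ at $b$ because $\log|W|$ is unbounded there. This gives the second bound. The third follows by integrating $(f^2)'=2ff'$. In particular, $G$ is Lipschitz near $b$.

Fix $\alpha>0$ so small that (2.4) and the tameness conditions hold on $\{0<\omega\le2\alpha\}$, with $(t-b)f'/f\ge1+c$ near any well that is a local maximum. We also require $\omega(t_j)>2\alpha$ for all $j$.

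## 3. The bad set and the phases

Fix $\delta_0$ so small that the *bad set* $Z=Z_{\delta_0}$ is nonempty and, by (C), every $x\notin Z_{2\delta_0}$ has the following properties.

- **(Z1)** If $\omega(u(x))\ge\alpha/2$, then $u(x)$ lies in the range of a layer and $g(x)\ge G(u(x))/2\ge c$. Moreover, $x$ is joined to $\Sigma$ by a segment of length at most $C$ that meets $\Sigma$ only at its end.
- **(Z2)** If $x\in\Sigma$, then on $B_2(x)$ we have $g\ge G(u)/2\ge c$ and $|\nu-\nu(x)|\le1/10$, and $\Sigma\cap B_2(x)$ is a single graph. Furthermore, $|\mathrm{II}(x)|^2\le C\kappa(B_1(x))$.

The last bound is the interior gradient estimate for $\operatorname{div}\big(u_3^2\nabla(u_i/u_3)\big)=0$, with $e_3=\nu(x)$. Intrinsic distances will be measured in $\Sigma^\circ=\Sigma\setminus Z$.

The first lemma says that little energy is stored near the wells.

**Lemma 3.1.** *Let $U$ be open, and let $\eta$ be Lipschitz with compact support, with $\partial U\cap\operatorname{supp}\eta\subset\Sigma$. For $0<\alpha'\le\alpha/2$,*
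$$\int_{U\cap\{\omega(u)\le\alpha'\}}(g^2+G(u)^2)\eta^2\le C\int_U\Big[\big(\alpha'\mathbf 1_{\{\alpha\le\omega(u)\le2\alpha\}}+\mathbf 1_Z\big)\eta^2+|\nabla\eta|^2\Big].$$

*Proof.* We treat one well at a time, and assume that it is $0$.

Suppose first that it is not a local maximum of $W$. On $[-\alpha,\alpha]$ put
$$\tau(t)=\max\{-\alpha',\min\{t,\alpha'\}\}+\alpha't-c_0 .$$
Here $c_0$ is chosen so that $\tau$ vanishes at $0$, $-\alpha$ or $\alpha$, according as $W$ has a minimum, increases or decreases. Extend $\tau$ linearly to $0$ at $\pm2\alpha$, and by zero beyond. Then $\tau f\ge0$. Testing (1.1) with $\tau(u)\eta^2\mathbf 1_U$ gives
$$\int_U(\tau'g^2+\tau f)\eta^2=-2\int_U\tau\eta\,\nabla u\cdot\nabla\eta .$$
The claim now follows from Young's inequality and these bounds:

- on $|t|<\alpha'$ we have $\tau'\ge1$ and, by (2.4), $\tau f\ge cG^2$;
- on $|t|<\alpha$ we have $\tau'>0$ and $\tau^2/\tau'\le C$;
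- on $\alpha<|t|<2\alpha$ we have $|\tau|+|\tau'|\le C\alpha'$.

If the well is a local maximum, then $\{\alpha\le|u|\le2\alpha\}\subset Z$ by (Z1). We argue as in Farina [8]. Let $\tau$ be smooth, supported in $[-2\alpha,2\alpha]$, and equal to $t$ on $[-\alpha,\alpha]$. Combine $Q(\tau(u)\eta\mathbf 1_U)\ge0$ with (1.1) tested against $\tau\tau'\eta^2\mathbf 1_U$. This gives
$$0\le\int_U(f'\tau^2-\tau\tau'f-\tau\tau''g^2)\eta^2+\tau^2|\nabla\eta|^2 .$$
On $[-\alpha,\alpha]$ we have $f't^2-tf\le-c|tf|$. Hence $\int_{U\cap\{|u|\le\alpha\}}|uf(u)|\eta^2$ obeys the required bound. The bound for $G^2$ follows from (2.4), and the bound for $g^2$ follows by testing (1.1) with $\tau(u)\eta^2\mathbf 1_U$. ∎

Next we show that stability also controls the set where $u$ turns back before reaching a well. Let $G_*$ be $G$ times a cutoff that equals $1$ on $\{\omega\le\alpha\}$ and $0$ on $\{\omega\ge2\alpha\}$. For a small fixed $\lambda<1/2$, define
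$$\hat g=\max\{g,\lambda G_*(u)\},\qquad\mathcal R=\{g<\lambda G_*(u)\},\qquad\hat\kappa=\kappa+|D^2u|^2\mathbf 1_{\mathcal R}.$$
For a unit vector $e$, let
$$N_e(p)=\max\{(e'\cdot p)_+:\ |e'|=1,\ \angle(e',e)\le\pi/6\}.$$
Thus $N_e(p)=|p|$ if $\angle(p,e)\le\pi/6$, and $N_e(p)=0$ if $\angle(p,-e)\le\pi/3$.

**Lemma 3.2.** *Suppose that near each point of an open set, $v$ coincides with $\hat g$, with some $N_e(\nabla u)$, or with $0$. Let $O$ be the interior of $\{v=\hat g\}$. Then, for every Lipschitz $\zeta$ compactly supported in the open set,*
$$Q(\zeta v)\le\int(1+16\cdot\mathbf 1_{\mathcal R})\,v^2|\nabla\zeta|^2-\int_{O\setminus\mathcal R}\kappa\zeta^2-\frac14\int_{O\cap\mathcal R}\hat\kappa\zeta^2 .$$

*Proof.* Locally, $v_0=\min\{v,g\}$ is a supremum of solutions of the linearized equation, so it is a subsolution. It equals $g$ on $O$. Together with (2.2), this gives
$$Q(\zeta v_0)\le\int v_0^2|\nabla\zeta|^2-\int_O\kappa\zeta^2 .$$

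The functions $v$ and $v_0$ differ only on $O\cap\mathcal R$, where $v=\lambda G_*(u)>g$. There (2.4) and $f(u)^2\le3|D^2u|^2$ give, for small $\lambda$,
$$|\nabla v|^2+|f'(u)|v^2\le C\lambda^2f(u)^2\le\tfrac14|D^2u|^2 .$$
Now expand
$$Q(\zeta v)=\int v^2|\nabla\zeta|^2+(|\nabla v|^2+f'v^2)\zeta^2+v\nabla v\cdot\nabla\zeta^2,$$
and compare with the same expression for $v_0$. On $O\cap\mathcal R$, use $|\nabla g|^2+\kappa=|D^2u|^2$ and
$$|(v\nabla v-g\nabla g)\cdot\nabla\zeta^2|\le\tfrac14|D^2u|^2\zeta^2+16v^2|\nabla\zeta|^2 .$$
What remains on that set is $-\frac12|D^2u|^2\zeta^2\le-\frac14\hat\kappa\zeta^2$. ∎

By (C) and (2.3), the mean of $g^2+G(u)^2$ over $B_R$ tends to zero, because this holds uniformly for the one-dimensional limits. Lemma 3.2 with $v=\hat g$ therefore gives
$$\hat\kappa(B_R)=o(R).\tag{3.1}$$

## 4. Flatness of the sheets

### 4.1. Cells, gaps and runs

Let $\beta$ be a small absolute constant, and let $M$ be a large constant depending on $\beta$ and $n$. For a large scale $s$, put $r=Ms/\beta$. Take $\delta_1$ from Lemma 2.2 with $\varepsilon=\beta^2/M$. A point $y\in\Sigma^\circ$ is *good* if it satisfies the hypothesis of that lemma in $\Sigma^\circ$.

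A *cell* is a ball $\mathbf B=B_{Ms}(x_0)$. Its *sheets* are the surfaces of Lemma 2.2(2) through the good points of $\mathbf B$. Each sheet lies within $\beta s$ of a plane.

By Lemma 2.2(1), two sheets are equal or disjoint in $B_{r/2}(x_0)$. Disjoint sheets cannot cross, so there are coordinates centered at $x_0$ in which all these planes have slope $O(\beta)$. The sheets are then ordered and, by (Z2), finite in number. They divide $B_{r/2}(x_0)$ into *slabs*, whose intersections with $\mathbf B$ are the *gaps*. A gap is *clean* if it misses $\Sigma\cup Z$ and $\hat\kappa(\text{gap})\le\delta$, where $\delta$ is fixed in Proposition 4.2.

A sheet in $\Sigma_j$ is *ascending* if $u>t_j$ just above it, and *descending* otherwise. Two consecutive sheets are *linked* if they lie in $\Sigma_j$ and $\Sigma_{j+1}$ for some $j$, and $t_j<u<t_{j+1}$ on the sides that face each other. Linked sheets have the same orientation.

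Suppose that two sheets are joined by a segment whose interior misses $\Sigma$. Then either they are linked, or they have the same level and opposite orientations. Such a segment exists whenever the two sheets bound a clean gap.

A *run* is a maximal sequence of linked sheets. It has at most $n$ members. A run is *regular* if all gaps adjacent to its sheets are clean.

### 4.2. Approximate minimality

Put $V(p)=p/\sqrt{1+|p|^2}$ and $\gamma=1/32$.

**Lemma 4.1.** *There is $C_1=C_1(n)$ with the following property. Take coordinates centered at a point of a regular run, and let $\rho\ge1$ satisfy $B_{C_1\rho}\subset\mathbf B$. Suppose that every sheet of the run meeting $B_{C_1\rho}$ coincides there with a graph over $D_{C_1\rho}$ of slope at most $1/10$. Then the graph $w$ through the origin satisfies*
$$\Big|\int V(\nabla w)\cdot\nabla\phi\Big|\le C\rho^{2-\gamma}\|\nabla\phi\|_\infty\qquad\text{for }\phi\in C_c^{0,1}(D_\rho).$$

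*Proof.* We may assume that $\rho$ is large and that $u_3>0$ on the graphs. Start from $w$. In each direction, keep adding the next sheet of the run as long as it comes within vertical distance $\rho$ of the previous one somewhere over $D_{2\rho}$. Call the resulting graphs $w_1<\dots<w_N$.

For $x'\in D_{2\rho}$, let $k(x')$ be the integral of $\hat\kappa$ along the part of the vertical line that lies in the gaps adjacent to the run. Then $\int k\le(n+1)\delta\le1$.

**Step 1: the pressure along vertical lines.** Put $q=(g^2+G(u)^2)^{1/2}$, so that $|P|\le q^2/2$. From each graph, follow the vertical line upward, and likewise downward, until one of the following occurs:

- (a) $\nu_3=1/2$;
- (b) $g=\lambda G_*(u)/2$;
- (c) the length reaches $\rho$;
- (d) another sheet is reached.

In case (d), the new sheet is an adjacent $w_j$, and we say that the line *crosses* the gap. This condition is symmetric in the two graphs.

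Let $J$ be the segment so obtained, and let $q_0=\min_Jq$. By the stopping rule and (Z1), $u_3\ge g/2\ge cq$ on $J$. Since $u$ is bounded, $|J|\le C/q_0$ and $\int_Jg^2\le C$. We claim that in cases (a)–(c),
$$q_0^3\le C(k+\rho^{-3}).\tag{4.1}$$
Case (c) is immediate. In case (a) we have $\int_J\mathcal A\ge c$, and so $k\ge cq_0^2/|J|\ge cq_0^3$.

In case (b), assume $q_0>0$. On a final piece $J'\subset\mathcal R$ of $J$, the ratio $g/G(u)$ drops from $\lambda$ to $\lambda/2$. There
$$\big|\partial_3\log(g/G(u))\big|\le|D^2u|/g+|f|g/G^2\le C|D^2u|/g .$$
Hence $\int_{J'}|D^2u|\ge cq_0$, and again $k\ge cq_0^2/|J|$. This proves (4.1).

Set $h=\rho^{-1/16}$, and call $x'$ *typical* if $k(x')\le h^6$. The remaining points have area at most $h^{-6}$.

By (2.1), $P$ oscillates by at most $Ck^{1/2}$ along each segment. The two outermost segments do not cross. Therefore, on all segments over a typical point,
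$$|P|\le C(k^{1/2}+\rho^{-2})\le Ch^3 .\tag{4.2}$$
Each such segment contains a point $z_0$ where $G(u)\le Ch^2$. If the line crosses, take the point where $u$ equals the well. Otherwise, take a minimum point of $q$.

Define $F_j(x')=g(z_0)^2/2$ if $x'$ is typical and the line crosses from $w_j$ to $w_{j+1}$. Define $F_j(x')=0$ otherwise, and put $F_0=F_N=0$. Let
$$E=k^{2/3}+\rho^{-2}+(hk)^{1/2},\qquad\text{so that}\qquad\int_{D_{2\rho}}E\le C\rho^{1-\gamma}.$$

On the part of a typical segment where $G(u)\le2h$, (4.2) gives $g\le Ch$. Thus $\int g^2\le Ch$ over that part, and $P$ oscillates there by at most $C(hk)^{1/2}$. It follows that, on this part of either segment lying between $w_j$ and $w_{j+1}$,
$$|P+F_j|\le CE.\tag{4.3}$$
The same holds on the two outermost segments, with $j=0$ and $j=N$. Comparing $z_0$ with a minimum point of $q$ also gives
$$0\le F_j\le C\big((w_{j+1}-w_j)^{-2}+E\big).\tag{4.4}$$

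**Step 2: the equation for each graph.** Consider the range of the layer to which $w_j$ belongs. Let $\chi(t)$ be supported in this range, equal to $1$ where $G\ge2h$, equal to $0$ where $G\le h$, and monotone on each of the two transition intervals.

On a typical line through $w_j$, we have $u_3\ge G(u)/4$ all the way out to the two levels where $G=h/2$. This stretch has length at most $C/h$. By the $C^2$ bounds, on every line within distance $ch^2$ of a typical one we still have $u_3\ge G(u)/8$ out to the levels where $G=h$.

Let $\vartheta$ be a cutoff supported on these lines, equal to $1$ at typical points, with $|\nabla\vartheta|\le Ch^{-2}$. Test $\operatorname{div}T=0$ with $\chi(u)\vartheta\phi\,e_3$ on the union of the stretches, and use $u$ as the vertical variable. By (2.1),
$$\int\Big(\int\chi\,\nabla'u\,du\Big)\cdot\nabla(\vartheta\phi)\,dx'=\int\vartheta\phi\Big(\int\chi'P\,du\Big)dx' .$$
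Both inner integrals are bounded.

On a typical line, the inner integral on the right is $F_j-F_{j-1}+O(E)$ by (4.3). Along the stretch, $\nu$ varies by at most $Ch^{-3/2}k^{1/2}$, and $|g-G(u)|\le2|P|/h$. So the inner integral on the left equals
$$-\sigma_jV(\nabla w_j)+O\big(h^{-2}(k^{1/2}+\rho^{-2})\big),\qquad\sigma_j=\int\chi G\in[c,C].$$
Consequently, if $\phi$ is supported in $D_{2\rho}$, with $|\phi|\le1$ and $|\nabla\phi|\le C\rho^{-3/4}$, then
$$\Big|\sigma_j\int V(\nabla w_j)\cdot\nabla\phi+\int(F_j-F_{j-1})\phi\Big|\le C\big(h^{-2}\rho^{1/4}+h^{-8}+\rho^{1-\gamma}\big)\le C\rho^{1-\gamma}.\tag{4.5}$$

**Step 3: the repulsion is small.** Let $\ell=\rho^{3/4}$, $d_j=w_{j+1}-w_j$ and $\Phi_j=(1-d_j/\ell)_+^2$. Let $\zeta$ be a standard cutoff between $D_\rho$ and $D_{2\rho}$. Define a symmetric matrix $\mathsf C$ by
$$(\mathsf CF)_j=\frac{F_j-F_{j+1}}{\sigma_{j+1}}+\frac{F_j-F_{j-1}}{\sigma_j},\qquad1\le j<N .$$
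Apply (4.5) to $w_{j+1}$ and to $w_j$ with $\phi=\Phi_j\zeta^2$. Since $V$ is strongly monotone on the slopes involved,
$$\int(\mathsf CF)_j\Phi_j\zeta^2\le\int\Big(-\frac c\ell\Phi_j^{1/2}|\nabla d_j|^2\zeta^2+2\Phi_j\zeta|\nabla d_j||\nabla\zeta|\Big)+C\rho^{1-\gamma}\le C\ell+C\rho^{1-\gamma}.$$

The matrix $\mathsf C$ is a discrete Dirichlet Laplacian. Hence there are $c_j\in(0,C]$ with $\mathsf Cc=(1,\dots,1)$. Multiplying by $c_j$ and summing, we find
$$\sum_j\int F_j\,\big(\mathsf C(c_i\Phi_i)_i\big)_j\,\zeta^2\le C\rho^{1-\gamma}.$$
The off-diagonal entries of $\mathsf C$ are nonpositive. So the coefficient of $F_j$ is at least $1/2$ where $d_j\le c'\ell$, for a small $c'>0$. Elsewhere the coefficient is bounded, and $F_j\le C(\rho^{-3/2}+E)$ by (4.4). We conclude that $\int_{D_\rho}F_j\le C\rho^{1-\gamma}$. The lemma now follows from (4.5). ∎

**Proposition 4.2** (Flatness). *If $M$ is large and $\delta$ is small, every regular run has the following properties.*

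1. *On its sheets in $B_{10s}(x_0)$ we have $\nu=\pm e_3+O(\beta)$, the sign being given by the orientation. Those sheets that meet $B_{2s}(x_0)$ are graphs $w$ over $D_{10s}$, with slope $O(\beta)$.*
2. *Consider a sequence of regular runs with $s\to\infty$. Suppose that $\kappa(B_1(y))\to0$ uniformly for points $y$ of the run in $B_{8s}(x_0)$. Then the graphs $w(s\,\cdot)/s$ subconverge in $C^1(\overline{D_5})$ to solutions of the minimal surface equation.*

*Proof.* By (Z2), on the run we have $|\mathrm{II}|^2\le C\delta$ and $\int|\mathrm{II}|^2\le C\delta$, up to distance $2$ from $\partial\mathbf B$.

Suppose that the hypothesis of Lemma 4.1 holds around a point at all scales $\rho\le t$, with slopes $O(\beta)$. Given $\psi\in H^1_0(D_{\rho/2})$, mollify it at the scale $\mu=\rho^{1-\gamma/2}$. Use $\|\operatorname{div}V(\nabla w)\|_{L^2}\le C$ for $\psi-\psi_\mu$, and Lemma 4.1 for $\psi_\mu$. This gives
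$$\Big|\int V(\nabla w)\cdot\nabla\psi\Big|\le C\big(\mu+\rho^{2-\gamma}/\mu\big)\|\nabla\psi\|_2\le C\rho^{1-\gamma/2}\|\nabla\psi\|_2 .$$

Let $p_\rho$ be the mean of $\nabla w$ over $D_\rho$, and let $X(\rho)^2$ be the mean of $|\nabla w-p_\rho|^2$. The map $p-V(p)$ has Lipschitz constant $O(\beta^2)$ on the slopes involved. Comparing $w$ with its harmonic replacement in $D_{\rho/2}$, we obtain, for a fixed small $\theta$,
$$X(\theta\rho)\le C\theta X(\rho)+C\theta^{-1}\big(\beta^2X(\rho)+\rho^{-\gamma/2}\big)\le\tfrac12X(\rho)+C\rho^{-\gamma/2}.$$
By the Poincaré inequality, $X\le C\sqrt\delta$ at every scale. Iterate down to a scale $\rho_1\ge1$, and use the bound on $D^2w$ below that scale. For $\rho\le t$ we get
$$|\nabla w(0)-p_\rho|\le C\Big(\sqrt\delta\,(\rho/t)^c+\rho_1^{-\gamma/2}+\rho_1\sup_{D_{\rho_1}}|D^2w|\Big).\tag{4.6}$$
With $\rho_1=\delta^{-1/4}$, the right side is at most $C\delta^{\gamma/8}$.

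Take $C_2=100C_1/\beta$ and $\varepsilon_1=\beta/C_2$. We prove the following by induction on dyadic $t\in[1,64s]$:

> For every $y$ on the run with $|y-x_0|\le Ms-C_2t$, the normal $\nu$ oscillates by at most $\varepsilon_1$ on $D(y,t)$.

For $t=1$ this holds if $\delta$ is small. Assume it for $t$, and let $|y-x_0|\le Ms-2C_2t$. By chaining intrinsic balls and using Lemma 2.2(1), each sheet of the run that passes within $20C_1t$ of $y$ is a single graph of slope $O(\beta)$ and radius $cC_2t$. These graphs are disjoint, so they have slope $O(\beta)$ over a common plane.

Thus (4.6) applies around every point of $D(y,2t)$, with top scale $8t$. The means at that scale differ by at most $C\sqrt\delta$. Hence $\nu$ oscillates by at most $C\delta^{\gamma/8}\le\varepsilon_1$ on $D(y,2t)$, and the induction is complete.

Take $M\ge100C_2$. Since each sheet is within $\beta s$ of a plane of slope $O(\beta)$, part (1) follows.

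In the situation of part (2), $\sup|D^2w|\to0$ by (Z2). So (4.6) shows that the rescaled gradients are asymptotically equicontinuous. The limits are minimal by Lemma 4.1. ∎

## 5. A geometric form of stability

The constants $\beta,M,\delta_1,\delta$ are now fixed. We will choose, in this order, a large $K$, a small $\varepsilon$, a small $\alpha'$ and a large $s$. The letter $C$ denotes constants independent of these four, and $C_K$ may depend on $K$.

### 5.1. The bounded cluster

Choose functions $\chi_k\ge0$ supported in $B_s(x_k)$, with $\sum\chi_k^2=1$ and $|\nabla\chi_k|\le C/s$. The centers $x_k$ form a lattice of mesh comparable to $s$. Let $\mathbf B_k$ be the cell centered at $x_k$. A gap is *heavy* if it misses $\Sigma\cup Z$ but is not clean.

Consider a point of $Z$, a point of $\Sigma^\circ$ that is not good, or a heavy gap. Each of these forces a fixed amount of $\hat\kappa$ within distance $Cs$. Let $\Lambda=C_Ks$ be large. By (3.1), there is $R$ such that $Z\cap B_R\neq\varnothing$ and all such objects meeting $B_{R+2\Lambda}$ lie in $B_{R+Cs}$. From now on we work in $B_{R+2\Lambda}$, and use only the cells centered in $B_{R+\Lambda}$.

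Let $S_0$ be the set of centers of a maximal disjoint family of balls $D(y,100r)\Subset\Sigma^\circ$ with $\int|\mathrm{II}|^2>\delta_1$. Let $S_1$ be the set of points of $\Sigma^\circ$ within intrinsic distance $300r$ of $S_0\cup Z$. It contains the intrinsic $s$-neighborhood of every point that is not good.

Let $\mathcal G$ be the union of the heavy gaps and the closed unit neighborhood of $S_1\cup Z$, and set
$$\mathfrak m=\hat\kappa(\mathcal G)\in(0,\infty).$$
A gap is *marked* if it meets $\mathcal G$. Unmarked gaps are clean.

**Lemma 5.1.** *We have $\operatorname{Area}(S_1)\le Cs^2\mathfrak m$. The total number of marked gaps, over all cells, is at most $C\mathfrak m$.*

*Proof.* The set $Z$ is covered by $C\mathfrak m$ unit balls. By (Z2), $\int_{S_1}|\mathrm{II}|^2\le C\mathfrak m$, and so $\#S_0\le C\mathfrak m$. Lemma 2.1 with $p=2$ and $\ell=1$ gives the area bound.

The cells have bounded overlap, so there are at most $C\mathfrak m$ heavy gaps. Each of them meets at most one gap of any given cell. Indeed, a sheet separating two of its points would lie between its bounding sheets, and would meet the segment joining the two points. It would therefore meet the heavy gap.

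By (Z2), a unit ball meets boundedly many slabs of a cell. Thus at most $C\mathfrak m$ gaps have a slab containing a point of $Z$.

For every other marked gap, the closure of its slab contains a point of $S_1$. Moving at most $s$ toward $S_0\cup Z$, we find a relatively compact ball $D(y,s)\subset S_1$ in that closure. This ball has area at least $cs^2$ or total curvature at least $c$. A point lies in at most two closed slabs of each cell, and the count follows. ∎

### 5.2. Blocks

In a given cell, a *cut* is an unmarked gap that lies between two different runs, both regular. The two sheets bounding a cut have opposite orientations. The cuts divide the remaining gaps and the sheets into *blocks*. A block is *marked* if it contains a marked gap, and *free* otherwise.

A free block that has sheets consists of one regular run. Every sheet of a marked block is within $2n$ places of a marked gap. So the marked blocks contain at most $C\mathfrak m$ sheets in total.

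To each block we attach a function $v$ on $B_{10s}(x_k)$:

- $v=\hat g$ on the block;
- $v=N_{\pm e_3}(\nabla u)$ on each adjacent cut, with the sign given by the orientation of the adjacent sheet of the block;
- $v=0$ elsewhere.

By Proposition 4.2(1), $N_{\pm e_3}(\nabla u)=\hat g$ near that sheet, and $N_{\pm e_3}(\nabla u)=0$ near the other sheet bounding the cut. Hence Lemma 3.2 applies to $v$.

For each run in a marked block, choose $\varrho\in[3s,(n+4)s]$ so that, over $D_{4s}$, none of its sheets comes within $s/10$ of the planes $x_3=\pm\varrho$. Call the parts of its sheets in $\overline{D_{3s}}\times[-\varrho,\varrho]$ *pieces*. Let $S$ be the union of $S_1$ and all the pieces, and let $d$ be the intrinsic distance to $S$.

A point of $\Sigma^\circ\setminus S$ is good. It belongs to a free block in every cell for which it lies in $B_{2s}(x_k)$.

Every good point of $S_1$ lies in a piece, so the boundary of $S$ in $\Sigma^\circ$ is covered by $C\mathfrak m$ pieces. Lemma 2.2(1) then gives
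$$\operatorname{Area}\{d<s\}\le Cs^2\mathfrak m .\tag{5.1}$$
It also shows that $\{0<d\le3Ks\}$ is covered by $C_K\mathfrak m$ intrinsic balls of radius $s$ centered at good points. In particular,
$$\operatorname{Area}\{d\le3Ks\}\le C_Ks^2\mathfrak m .\tag{5.2}$$

**Lemma 5.2.**

1. *If $y\in B_{8s}(x_k)$ lies on a sheet of a free block, then $\kappa(B_1(y))\le C/\log s$.*
2. *Given $K$ and $\varepsilon$, there is $\varepsilon_2>0$ such that the following holds for large $s$. Let $w<w'$ be consecutive sheets of a free block, both meeting $B_{2s}(x_k)$, with $\min_{\overline{D_s}}(w'-w)\le\varepsilon_2s$. Then the values of $\min\{d,2Ks\}$ at $(x',w(x'))$ and $(x',w'(x'))$ differ by at most $\varepsilon s$, for every $x'\in D_s$.*

*Proof.* (1) The function $v$ of the block is supported in at most $n+1$ clean gaps. Lemma 3.1, (Z1) and Lemma 2.2(1) give $\int_{B_\rho(y)}v^2\le C\rho^2$ for $1\le\rho\le s$. Apply Lemma 3.2 with a logarithmic cutoff between $B_1(y)$ and $B_s(y)$.

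(2) By part (1), Proposition 4.2(2) applies to free blocks. Ordered minimal graphs that touch must coincide. By compactness, for every $\varepsilon'$ there is $\varepsilon''$ with the following property for large $s$. If two consecutive sheets of a free block are $\varepsilon''s$-close at a point of $B_{3s}(x_k)$, then
$$|w'-w|\le\varepsilon's,\qquad|\nabla w'-\nabla w|\le\varepsilon'\qquad\text{over }D_{5s}.$$
If the upper or lower of two such sheets just misses $B_{2s}(x_k)$, the same holds, since Proposition 4.2 has room to spare.

Let $y,y'$ be the two points in the statement, in either order, and suppose that $d(y)\le2Ks$. Divide a shortest path from $y$ to $S$ into at most $2K+1$ arcs of length at most $s$. Each arc starts outside $S$, so it lies on a free block of a cell with the starting point in $B_s(x_k)$.

We project the arcs one after another onto the linked sheet, starting from $y'$. At each step, the two current points are joined by a short segment whose interior misses $\Sigma$, and they have different levels. So they do lie on linked sheets of the next cell.

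Apply the closeness property $2K+2$ times, and take $\varepsilon_2$ small. We obtain a path from $y'$ of length at most $d(y)+\varepsilon s/2$. It ends at a point $y'_*$ joined to some $y_*\in S$ by such a segment, of length at most $c\varepsilon s$.

It remains to check that $d(y'_*)\le\varepsilon s/2$. Suppose $y_*'\notin S$. Then $y_*'$ lies on a free block, and so does $y_*$. Hence $y_*\notin S_1$, and $y_*$ lies in a piece of some cell. In that cell, the good point $y'_*$ lies on a linked sheet, which belongs to the same run. By the choice of $\varrho$, this sheet also contributes a piece. Near $y_*'$ it is a graph of small slope, so that piece is within intrinsic distance $Cc\varepsilon s$ of $y_*'$. ∎

### 5.3. The stability inequality

Put $\Sigma_j^+=\Sigma_j\cap\{0<d\le Ks\}$. Given $\alpha'$, set
$$I_j=(b_{j-1}+\alpha',\,b_j-\alpha'),\qquad\bar\sigma_j=\int_{I_j}G .$$
By Lemma 5.2(1) and (C), on balls of any fixed radius around points of $\Sigma_j^+$, the function $u$ is $o(1)$-close to a layer as $s\to\infty$.

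Hence, for $t\in I_j$, moving along normal lines defines an embedding $\pi_t$ of a neighborhood of $\overline{\Sigma_j^+}$ into $\{u=t\}$. It distorts lengths by a factor $1+o(1)$. We use it to transport $d$ to $\Sigma^t=\pi_t(\Sigma_j^+)$.

Call $\varphi\in C^{1,1}([0,\infty))$ *admissible* if it is nonincreasing and
$$\varphi(0)=1,\qquad\varphi=0\text{ on }[Ks,\infty),\qquad|\varphi'|\le2/s,\qquad|\varphi''|\le4/s^2 .$$

**Proposition 5.3.** *Given $K$, let $\varepsilon$ be small. If $\alpha'$ is small and then $s$ is large, every admissible $\varphi$ satisfies*
$$\frac{\mathfrak m}8+\frac12\sum_j\int_{I_j}G(t)\int_{\Sigma^t}|\mathrm{II}|^2\varphi(d+C\varepsilon s)^2\,dt\le2\sum_j\bar\sigma_j\int_{\Sigma_j^+}\varphi'(d)^2+C\mathfrak m\,s^2\|\varphi'\|_\infty^2 .$$

*Proof.* Define the *core* by $\mathcal C=\{\omega(u)>\alpha'\}\setminus Z_{\delta'}$. Here $\delta'$ and $L$ depend on $\alpha'$. They are chosen by (C) so that, for $x\in\mathcal C$, the function $u$ is very close to a layer on a ball $B_L(x)$ containing the nearest point $y(x)\in\Sigma$. In this way we ensure that $\mathcal C\cap\mathcal R=\varnothing$, that $y(x)\notin Z$, that $|\nu(x)-\nu(y(x))|\le\beta$, and that
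$$\int_{\mathcal C}g^2H(y(x))\,dx\le\tfrac{11}{10}\sum_j\bar\sigma_j\int_{\Sigma_j\setminus Z}H\qquad\text{for all }H\ge0.\tag{5.3}$$

**Step 1: the test function.** We give each block $i$, belonging to a cell $k$, a coefficient $\psi_i$ on $B_s(x_k)$. For a marked block, $\psi_i=1$.

For a free block, consider its sheets $w_1<w_2<\dots$ that meet $B_{2s}(x_k)$. If there are none, put $\psi_i=0$. Otherwise assign to $w_j$ the function $\varphi\big(d(x',w_j(x'))\big)$, with one exception. If $\min_{\overline{D_s}}(w_j-w_{j-1})\le\varepsilon_2s$, we assign to $w_j$ the function already assigned to $w_{j-1}$.

Extend these functions vertically, interpolating linearly across the middle third of each gap that is not exceptional in this sense. Then $|\nabla\psi_i|\le C/(\varepsilon_2s)$. For large $s$, these middle thirds miss the core.

Put
$$\zeta_i=\chi_k\psi_i,\qquad\xi=\Big(\sum_i\zeta_i^2v_i^2\Big)^{1/2}.$$
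This function is Lipschitz and supported in $B_{R+\Lambda/2}$.

Fix a point of $\mathcal C$ and a cell with $\chi_k\ne0$ there. Near this point, exactly one block of the cell has $v_i=g$, namely the block containing $y(x)$, and the others have $v_i=0$. Write $\psi_{(k)}$ for its coefficient. Then on $\mathcal C$ we have $\xi=g\eta$, where $\eta^2=\sum_k\chi_k^2\psi_{(k)}^2$.

Everywhere, $|\nabla\xi|^2\le\sum_i|\nabla(\zeta_iv_i)|^2$. On $\mathcal C$, the difference between the two sides is exactly
$$g^2\Big(\sum_k|\nabla(\chi_k\psi_{(k)})|^2-|\nabla\eta|^2\Big).$$
Moreover, in every cell almost every point of $\mathcal G$ lies in a marked block. Therefore $Q(\xi)\ge0$ and Lemma 3.2 give
$$\frac{\mathfrak m}4+\int_{\mathcal C\setminus\mathcal G}\kappa\eta^2\le\int_{\mathcal C}g^2|\nabla\eta|^2+17\sum_i\int_{\mathbb R^3\setminus\mathcal C}v_i^2|\nabla\zeta_i|^2 .\tag{5.4}$$

**Step 2: the terms on the core.** Let $x\in\mathcal C$ and $y=y(x)$. By Lemma 5.2(2), we have $\psi_{(k)}(x)=\varphi(d_k)$, where $d_k$ is within $C\varepsilon s$ of $\min\{d(y),2Ks\}$. This includes marked blocks, for which $y\in S$ and we take $d_k=0$.

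Also $|\nabla\psi_{(k)}|\le(1+C\beta)|\varphi'(d_k)|$. Since $\sum\chi_k^2=1$,
$$|\nabla\eta|\le\max_k|\nabla\psi_{(k)}|+\frac Cs\operatorname{osc}_k\psi_{(k)}\le(1+C\beta)|\varphi'(d(y))|+\frac{C\varepsilon}s .$$
Furthermore, $\eta\ge\varphi(d(y)+C\varepsilon s)$, and $\eta=0$ if $d(y)>2Ks$. By (5.1)–(5.3),
$$\int_{\mathcal C}g^2|\nabla\eta|^2\le2\sum_j\bar\sigma_j\int_{\Sigma_j^+}\varphi'(d)^2+C\mathfrak ms^2\|\varphi'\|_\infty^2+C_K\varepsilon^2\mathfrak m .$$

For large $s$, the surfaces $\Sigma^t$ lie in $\mathcal C$. They miss $\mathcal G$, because the gaps adjacent to a free sheet are unmarked. On them, $g=(1+o(1))G(t)$. By the coarea formula, $\int_{\mathcal C\setminus\mathcal G}\kappa\eta^2$ is at least the curvature term in the statement.

**Step 3: the error outside the core.** By Lemma 5.1 and the covering that precedes (5.2), the functions $\zeta_iv_i$ that are not identically zero involve at most $C_K\mathfrak m$ gaps in total. Apply Lemma 3.1 in each of these gaps, with a cutoff between $B_s(x_k)$ and $B_{2s}(x_k)$.

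By (Z1) and (2.3), the volume of $\{\alpha\le\omega(u)\le2\alpha\}$ in such a gap, within $B_{2s}(x_k)$, is at most $Cs$ plus a constant times the area of $\Sigma^\circ$ in its closure. These areas add up to at most $C_Ks^2\mathfrak m$, since the points that are not on sheets lie in $S_1$. By (2.3), the set $Z_{\delta'}$ has volume at most $C(\alpha')s$ in each cell.

Since $v_i^2\le g^2+G(u)^2$, the last term of (5.4) is at most
$$C_K\,\varepsilon_2^{-2}\big(\alpha'+C(\alpha')/s\big)\,\mathfrak m .$$
Choose $\varepsilon$, then $\alpha'$, then $s$, so that this quantity and $C_K\varepsilon^2\mathfrak m$ together are at most $\mathfrak m/8$. ∎

## 6. Proof of Theorem 1.1

Fix $K$ large, and choose the other parameters as in Proposition 5.3, with $C_K\varepsilon\le1$.

**Step 1: quadratic area growth.** For $s\le\rho\le Ks$, take $\varphi(\tau)=(1-\tau/\rho)_+^2$. Let $d_t$ be the intrinsic distance to $\pi_t(\partial S)$ on $\Sigma^t$, so that $d_t=(1+o(1))d$. For a suitable $\rho'=\rho-O(\varepsilon s)$,
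$$\varphi(d+C\varepsilon s)\ge(1-C\varepsilon)(1-d_t/\rho')_+^2 .$$
Apply Lemma 2.1 on $\Sigma^t$ with $p=4$ and $\ell=s/2$. Using (5.1), and then (5.2), we get
$$\int_{\Sigma^t}|\mathrm{II}|^2\Big(1-\frac{d_t}{\rho'}\Big)_+^4\ge\frac{24}{\rho'^2}\int_{\Sigma^t}\Big(1-\frac{d_t}{\rho'}\Big)_+^2-C\mathfrak m\ge6\int_{\Sigma_j^+}\varphi'(d)^2-C\mathfrak m-C_K\varepsilon\mathfrak m .$$
Proposition 5.3 now yields
$$(3-C\varepsilon)\sum_j\bar\sigma_j\int_{\Sigma_j^+}\varphi'(d)^2\le2\sum_j\bar\sigma_j\int_{\Sigma_j^+}\varphi'(d)^2+C\mathfrak m .$$
Absorbing the sum on the right, we conclude that
$$\operatorname{Area}\{0<d<\rho/2\}\le C\mathfrak m\rho^2\qquad\text{for }s\le\rho\le Ks,\tag{6.1}$$
with $C$ independent of $K$.

**Step 2: the logarithmic cutoff.** Take
$$\varphi(\tau)=\Big(1-\frac{\log(1+\tau/s)}{\log(K/2)}\Big)_+^2 .$$
This function is admissible and vanishes for $\tau\ge Ks/2$. It satisfies $|\varphi'|\le2/\big((s+\tau)\log(K/2)\big)$. Summing (6.1) over dyadic scales gives
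$$\sum_j\int_{\Sigma_j^+}\varphi'(d)^2\le\frac{C\mathfrak m}{\log K}.$$
Proposition 5.3 then implies $\mathfrak m/8\le C\mathfrak m/\log K$. Since $0<\mathfrak m<\infty$ and $C$ does not depend on $K$, this is false for large $K$. Hence $u$ is one-dimensional. ∎

## Appendix. Proof of Lemmas 2.1 and 2.2

By approximation, we may assume that the surface is smooth. In Lemma 2.1 we may also assume that the closed set is a smooth domain.

Let $J$ be the Jacobian along a geodesic that minimizes the distance to this set, or to a point. Before the cut time, $J>0$ and $J''\le\frac12|\mathrm{II}|^2J$. By the mean value theorem, $J'\le J(b)/b$ somewhere in $(0,b)$. Integrating twice gives
$$J(t)\le\frac tbJ(b)+\frac12\int_0^t(t-\tau)|\mathrm{II}|^2J\,d\tau\qquad\text{for }0<b\le t.\tag{A.1}$$

*Proof of Lemma 2.1.* This is a scale-invariant form of [4, Lemma 5.3]. Let $\Theta=\operatorname{Area}\{0<d<\ell\}$ and $\psi(t)=(1-t/r)_+^p$. Choose $b\in(\ell/2,\ell)$ so that the total Jacobian of the geodesics at time $b$ is at most $2\Theta/\ell$.

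Multiply (A.1) by $\psi''(t)$, and integrate over $t>b$ and over all geodesics. Since $\int_\tau^\infty(t-\tau)\psi''\,dt=\psi(\tau)$, we obtain
$$\int_{d>b}\psi''(d)\le\frac{4\Theta}{\ell^2}+\frac12\int_{d>0}|\mathrm{II}|^2\psi(d).$$
The region $\{0<d\le b\}$ adds at most $12\Theta/\ell^2$. ∎

*Proof of Lemma 2.2.* Let $z\in D(y,10r)$, let $d$ be the intrinsic distance to $z$, and let $A(\rho)=\operatorname{Area}D(z,\rho)$ for $\rho\le50r$. The Michael–Simon inequality gives $A\ge c\rho^2$. Letting $b\to0$ in (A.1) gives $A\le C\rho^2$.

Multiplying (A.1) by $b$ and integrating over $b\in(0,t)$ gives $\rho A'\le2A+C\delta_1\rho^2$. Hence
$$\int_{D(z,\rho)}d\le2\int(\rho-d)_++C\delta_1\rho^3 .$$
The first variation formula for the field $(\rho-d)_+(x-z)$ gives
$$2\int(\rho-d)_+\le\int_{D(z,\rho)}|x-z|+C\sqrt{\delta_1}\,\rho^3 .$$
So the nonnegative $2$-Lipschitz function $d-|x-z|$ has integral at most $C\sqrt{\delta_1}\rho^3$ over $D(z,\rho)$. By the lower area bound, it is at most $C\delta_1^{1/6}\rho$ on $D(z,\rho/2)$. It follows that $|x-z|\ge\frac9{10}d(x)$ on $D(y,10r)$. This proves (1).

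In particular, $D(y,10r)$ has no boundary in $B_{8r}(y)$, has area at most $Cr^2$, and has total curvature at most $\delta_1$. We can thus apply Simon's graphical decomposition lemma [17, Lemma 2.1]. It gives $\sigma\in(2r,4r)$ such that the component through $y$ in $\overline B_\sigma(y)$ is a topological disc with the following property. Outside finitely many subdiscs of total diameter $o(r)$, which miss $\partial B_\sigma(y)$, it is a graph over a plane, with height $o(r)$ and slope $o(1)$ as $\delta_1\to0$.

This disc contains $D(y,10r)\cap B_r(y)$, and its boundary is a graph over a closed curve close to a great circle. This proves (2). ∎
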